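\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\B}{\{0,1\}}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathbf J}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\xcp}{\xc_{\mathrm{psd}}}
\newcommand{\rkp}{\rk_{\mathrm{psd}}}

\title{Linearizing Boolean Circuits with Applications to\\ Extended Formulations and Nonnegative Rank}
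\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach to every Boolean circuit polynomially many new variables in which a basic high-degree argument about the circuit becomes a constant-degree one. We use them to determine two quantities up to polynomial factors. The first is the extension complexity of a $0/1$-set of constant notch, that is, a set meeting every face of the cube of some fixed dimension. The second is the nonnegative rank of the matrix $(\dist(a,b)-1)$, where $a$ and $b$ range over the zeros and ones of a Boolean function and $\dist$ is Hamming distance. Both are polynomially equivalent to \emph{circuit size}. The best previous upper bounds were in terms of \emph{formula size}.

This answers a question of Fiorini, Huynh and Weltge, and closes the gap between two theorems of Hrube\v{s}. In particular, every language has an explicit family of $0/1$-polytopes that admits polynomial-size linear programs if and only if the language is in $\mathsf{P/poly}$.
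\end{abstract}

\tableofcontents

\section{Introduction}

An \emph{extended formulation} describes a polytope as the projection of the feasible region of a linear program. The least number of inequalities in such a description is the \emph{extension complexity} $\xc$, and its analogue for semidefinite programs is $\xcp$. Additional variables can make a description exponentially shorter, and much work has gone into understanding when they do. In this work we show that, for a natural class of $0/1$-polytopes, the answer is given by Boolean circuits. Our method is to take a proof of high degree and to introduce a small set of variables in which it has constant degree.

\paragraph{Extended formulations and computation.}
For $X\subseteq\B^n$, let $C(X)$ be the least size of a circuit accepting exactly $X$. Gates have fan-in at most two, and the $n$ inputs count towards the size. If $\conv(X)$ has a small linear or semidefinite formulation, then $C(X)$ is small, even when the formulation has irrational coefficients \cite{Rot13,BDP15}. The converse fails in general. Hamiltonian cycles and perfect matchings are easy to recognize, but their polytopes have superpolynomial extension complexity \cite{FMPTW15,Rot17}. A circuit does give a small linear program with the right \emph{integer points} \cite{Yan91,ABTW19}, but this program need not describe their convex hull.

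\paragraph{Sets of bounded notch.}
The following parameter measures how deeply a valid inequality can cut into the cube. For $a_i\in\B$ we read $|x_i-a_i|$ as the affine function $x_i$ or $1-x_i$.

\begin{definition}[Notch, \cite{BFHW18,FHW21}]
Let $1\le\nu\le n$. Every linear inequality can be written as
\begin{equation}\label{eq:standard}
\sum_{i=1}^n c_i\,|x_i-a_i|\ \ge\ \delta,\qquad a\in\B^n,\quad c\ge0 .
\end{equation}
It has \emph{notch at most $\nu$} if any $\nu$ of the coefficients $c_i$ sum to at least $\delta$. A set $X\subseteq\B^n$ has \emph{notch at most $\nu$} if every $\nu$-dimensional face of the cube contains a point of $X$.
\end{definition}

If $X$ has notch at most $\nu$, then so does every inequality valid for $X$, as one sees from the $\nu$-dimensional faces through $a$. Linear optimization over a set of constant notch takes polynomial time given a membership oracle. Nevertheless, by counting, some sets of notch one have extension complexity $2^{\Omega(n)}$. Fiorini, Huynh and Weltge therefore asked which sets of constant notch admit polynomial-size formulations \cite[Section ``Constant notch $0/1$-sets'']{FHW21}. They gave a partial answer: if $X$ has notch at most $\nu$ and is defined by a Boolean formula of size $L$, then $\xc(\conv X)\le 2nL^{\nu}$.

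\paragraph{Distance matrices.}
For a nonconstant $f\colon\B^n\to\B$, let $M_f$ be the matrix of Hamming distances $\dist(a,b)$ with $a\in f^{-1}(0)$ and $b\in f^{-1}(1)$. Let $\J$ be the all-ones matrix and put $C(f)=C(f^{-1}(1))$. Hrube\v{s} found two connections between the nonnegative rank $\rk_+$ and Boolean complexity.
\begin{itemize}
\item If $f$ has a small \emph{formula}, then $\rk_+(M_f-\J)$ is small \cite{Hru12}. This is an algebraic form of the Karchmer--Wigderson game \cite{KW90}. Its monotone version underlies both lower and upper bounds for extended formulations \cite{GJW18,BFHS17}.
\item If $f$ has a small \emph{circuit}, then $\rk_+(M_f-\e\J)=O(C(f))$ for some tiny $\e>0$ that depends on the circuit \cite{Hru20}.
\end{itemize}
The second theorem is part of a program of ``$\e$-sensitive'' lower bounds, in which one must handle the limit $\e\to0$; see \cite{Par26} for a recent account. The two theorems leave open whether $\rk_+(M_f-\J)$ can be superpolynomial for a function with small circuits. We know of no earlier bound polynomial in $C(f)$ for any constant $\e>0$.

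\paragraph{Previous work on reducing the degree of proofs.}
Our method resembles the linearization technique of Steurer and Tiegel \cite{ST21}. They give each monomial of a sum-of-squares proof its own variable, so that the cost of the proof depends on how many monomials it has and not on their degree. Mastrolilli \cite{Mas20} uses selected high-degree polynomials in a similar spirit for covering problems. We work with Sherali--Adams proofs \cite{SA90}. The new difficulty is that one set of variables must serve exponentially many proofs.

To overcome it we borrow two ideas. Searching for the first difference between two strings by hashing is standard in communication complexity, where it solves every Karchmer--Wigderson game with $O(\log n)$ bits and small error \cite{RW89}. Our hash function is a low-degree extension, analyzed one variable at a time as in the sum-check protocol \cite{LFKN92}. Kalai, Raz and Rothblum \cite{KRR22} add low-degree extensions to a circuit to keep errors from multiplying under locally consistent distributions, and their argument is the closest precedent for Section~\ref{sec:circuits}. It uses polylogarithmic locality, which corresponds to linear programs of quasi-polynomial size. We need polynomial size and no error at all.

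\subsection{Results}

Our main theorem replaces formulas by circuits in the result of Fiorini, Huynh and Weltge. Throughout, $n\ge2$, logarithms are binary, and the constants in $O(\cdot)$ are absolute unless stated otherwise.

\begin{theorem}[Bounded notch]\label{thm:notch}
Given a circuit of size $C$ accepting a nonempty set $X\subseteq\B^n$, and $1\le\nu\le n$, one can construct in time $C^{O(1)}n^{O(\nu)}$ a linear program with coefficients in $\{0,\pm1\}$ whose projection $Q$ has the following properties: $X\subseteq Q\subseteq[0,1]^n$, and $Q$ satisfies every inequality of notch at most $\nu$ that is valid for $X$.

Consequently, if $X$ has notch at most $\nu$, then
\[
\xc(\conv X)\le C(X)^{O(1)}n^{O(\nu)}\qquad\text{and}\qquad C(X)\le\bigl(n+\xcp(\conv X)\bigr)^{O(1)} .
\]
\end{theorem}

This answers their question: a family of sets of constant notch has polynomial-size extended formulations if and only if it has polynomial-size circuits. For distance matrices we obtain the following, where $\rkp$ denotes positive semidefinite rank.

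\begin{theorem}[Circuit size as a rank]\label{thm:rank}
For every nonconstant $f\colon\B^n\to\B$ and every $0<\e\le1$,
\[
\rk_+(M_f-\e\J)\le C(f)^{O(1)}\qquad\text{and}\qquad C(f)\le\bigl(n+\rkp(M_f-\e\J)+\log(1/\e)\bigr)^{O(1)} .
\]
\end{theorem}

Thus $\rk_+(M_f-\J)$, which was introduced to bound formula size, measures circuit size. It cannot give a superpolynomial formula lower bound for a function in $\mathsf{P/poly}$. Conversely, a superpolynomial lower bound for it at $\e=1$ already gives a superpolynomial circuit lower bound, with no need to let $\e$ tend to zero.

In both theorems the first inequality is the new one. The second is an adaptation of \cite{Rot13,BDP15}, which we prove for completeness. We have not optimized the exponents. We do not know whether the term $\log(1/\e)$ can be removed, and we make no claim about monotone circuits.

Every Boolean function can be encoded by a set of notch one. Define
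\[
X_f=\{(z,p)\in\B^n\times\B:\ f(z)=1\ \text{ or }\ z_1+\dots+z_n+p\text{ is odd}\},\qquad P_f=\conv(X_f).
\]

\begin{corollary}\label{cor:language}
The quantities $C(f)$, $n+\xc(P_f)$ and $n+\xcp(P_f)$ are polynomially equivalent. In particular, $\mathsf{NP}\not\subseteq\mathsf{P/poly}$ if and only if the polytopes $P_f$ of the satisfiability problem have superpolynomial extension complexity.
\end{corollary}

\begin{corollary}\label{cor:hard}
There is a constant $\gamma>0$ such that the following holds if one-way functions exist. For no $\beta>0$ is there a randomized polynomial-time algorithm that, given the $N$ vertices of a $0/1$-polytope $P$, distinguishes $\xc(P)\le N^\beta$ from $\xcp(P)\ge N^\gamma$.
\end{corollary}

The last corollary transfers the natural proofs barrier \cite{RR97} to extension complexity. With \cite{FHW21} in place of Theorem~\ref{thm:notch}, the same argument would need pseudorandom functions with small formulas.

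\section{Techniques}

We describe the case of notch one. Fix a circuit accepting $X$. For each $a\notin X$ we want to prove $\sum_i|x_i-a_i|\ge1$, using a small set of variables that does not depend on $a$.

Let $y_1,\dots,y_N$ list the inputs and then the gates, and let $\Delta_t$ indicate that $y_t$ differs from its value on input $a$. The output differs. A gate $t$ can differ only if one of its inputs $j,j'$ does, so $\Delta_t\le\Delta_j+\Delta_{j'}$. Chaining these inequalities counts every path through the circuit and yields only $\sum_{i\le n}\Delta_i\ge2^{-N}$.

A proof of high degree loses nothing. The products $T_t=\Delta_t\prod_{j<t}(1-\Delta_j)$ indicate the \emph{first} difference. They sum to one and vanish at every gate, so $\sum_{i\le n}\Delta_i\ge\sum_{i\le n}T_i=1$. This proof has only $N$ high-degree terms, which makes it a candidate for linearization. However, the terms depend on $a$, and there are exponentially many of them in total.

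\paragraph{Sharing terms by hashing.}
We replace the test that two prefixes agree by tests that their hash values agree. The hash values of $y$ are our new variables, and $a$ only determines the constants they are compared with. It is not enough that collisions are rare, because this fact must itself have a proof in the new variables. We therefore hash along a tree. Each level loses little, for a reason that can be checked by looking at one node and its children. These losses are \emph{added}, so the degree of the proof does not grow with the depth of the tree. The result is a family of functions $F_t$ that approximate the $T_t$.

\paragraph{Controlling all gates at once.}
The error of this approximation is too large for a union bound over the gates. Instead we run the search twice. If the first run stops at a gate, then an input of that gate differs, so the second run is likely to stop strictly earlier. But if the second run stops somewhere, then the first is unlikely to stop later. Hence the first run rarely stops at a gate. Both steps are products of two inequalities we have already proved.

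\paragraph{Removing the error.}
So far we only get $\sum_i|x_i-a_i|\ge1/2$. To finish, compare the parities of $x$ and $a$. If they differ, binary search finds a differing coordinate without error. If they agree, then every differing coordinate found by hashing leads, by binary search, to a second one. This doubles the bound. For notch $\nu$ we use the syndrome of a code of distance greater than $2\nu$ in place of parity. The step that uses the circuit can be summarized as follows.

\begin{theorem}[Informal]
A circuit of size $C$ accepting $X$ has $C^{O(1)}$ new variables with the following property. For every $a\notin X$ there is a constant-degree proof that a certain random experiment finds, with probability at least $1/2$, a coordinate in which $x$ differs from $a$.
\end{theorem}

\section{Preliminaries}

\subsection{Factorizations}

The nonnegative rank of a matrix $S$ is the least $r$ such that $S_{ab}=\langle A_a,B_b\rangle$ with $A_a,B_b\in\mathbb R^r_{\ge0}$. The positive semidefinite rank is defined in the same way with positive semidefinite $r\times r$ matrices. Likewise, $\xcp(P)$ is the least $r$ such that $P$ is an affine image of an affine slice of the cone of such matrices. We have $\rkp\le\rk_+$ and $\xcp\le\xc+O(1)$.

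\begin{fact}[\cite{Yan91,GPT13}]\label{fact:slack}
Let $P$ be a polytope. Any matrix of values $\ell(b)$, where the rows $\ell$ are affine functions nonnegative on $P$ and the columns $b$ are points of $P$, has positive semidefinite rank at most $\xcp(P)+O(1)$.
\end{fact}

\subsection{Local proofs}

\begin{definition}[Lifting]
A \emph{lifting} of $X\subseteq\B^n$ consists of:
\begin{itemize}
\item \emph{variables}, including $x_1,\dots,x_n$, each with a finite domain and an intended value at every point of $X$;
\item \emph{bags}, which are sets of variables and include all singletons;
\item \emph{axioms}, which are relations among the variables that the intended values satisfy at every point of $X$.
\end{itemize}
It has \emph{size} at most $M$ if there are at most $M$ bags and $M$ axioms, every bag has at most $M$ assignments, and every axiom can be evaluated in time $M$.
\end{definition}

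We treat the variables as formally independent and work with real functions on the product of their domains. An assignment to a set $U$ of variables is \emph{consistent} if it satisfies every axiom whose variables all lie in $U$.

\begin{definition}[Local proof]
A \emph{$k$-term} is a function that depends only on a union $U$ of at most $k$ bags and is nonnegative on all consistent assignments to $U$. We write $P\preceq_kP'$ if $P'-P$ is a sum of $k$-terms, and call $k$ the \emph{level} of this proof. We write $P\equiv_kP'$ if also $P'\preceq_kP$.
\end{definition}

Adding, averaging and chaining inequalities does not increase the level, however often this is done. The product of a $k$-term and a $k'$-term is a $(k+k')$-term. Hence
\[
P\preceq_kP'\ \text{ and }\ 0\preceq_{k'}R\qquad\Longrightarrow\qquad PR\preceq_{k+k'}P'R .
\]
The next lemma is the Sherali--Adams form of linearization \cite{SA90,ST21}. We defer its standard proof to Appendix~\ref{app:lin}.

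\begin{lemma}[Linearization]\label{lem:lin}
Given a lifting of $X$ of size $M$ and $k\ge1$, let $\mathcal L$ be the set of affine functions $\ell(x)$ with $\ell\succeq_k0$. One can construct in time $M^{O(k)}$ a linear program with coefficients in $\{0,\pm1\}$ whose projection $Q$ satisfies $X\subseteq Q\subseteq[0,1]^n$, and on which every $\ell\in\mathcal L$ is nonnegative. Moreover, the matrix $(\ell(b))_{\ell\in\mathcal L,\,b\in X}$ has nonnegative rank $M^{O(k)}$.
\end{lemma}

\section{Degree reduction for circuits via hashing}\label{sec:circuits}

In this section all proofs have level $O(1)$, and we omit the subscript. Our goal is the formal version of the theorem from the overview.

\begin{theorem}\label{thm:circuit}
Given a circuit of size $C$ accepting $X$, one can construct in time $C^{O(1)}$ a lifting of $X$ of size $C^{O(1)}$ with the following property. For every $u\in\B^n\setminus X$ there are functions $\Omega_1,\dots,\Omega_n$ such that
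\[
\Omega_i\succeq0,\qquad \Omega_i=\Omega_i\cdot\ind{x_i\ne u_i},\qquad \tfrac12\preceq\sum_{i=1}^n\Omega_i\preceq1 .
\]
\end{theorem}

The main ingredient is a substitute for the first difference of two strings. We prove it at the end of the section. The index $N+1$ stands for the outcome that no difference was found.

\begin{lemma}\label{lem:first}
Let $y_1,\dots,y_N$ be Boolean variables of a lifting. In time $N^{O(1)}$ one can add variables, bags and axioms, of size $N^{O(1)}$, such that the following holds. For every $a\in\B^N$, writing $\Delta_t=\ind{y_t\ne a_t}$, there are functions $F_1,\dots,F_{N+1}$ with
\begin{enumerate}
\item[(i)] $F_t\succeq0$ for all $t$, and $\sum_{t=1}^{N+1}F_t=1$;
\item[(ii)] $F_t=\Delta_tF_t$ for all $t\le N$;
\item[(iii)] $\Delta_j\sum_{t>j}F_t\preceq\frac14\Delta_j$ for all $j\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
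Let $y_1,\dots,y_N$ be $x_1,\dots,x_n$ followed by one variable for each gate, in topological order. We may assume that $y_N$ is a gate and is the output. The axioms are the gate equations and $y_N=1$. Extend this lifting by Lemma~\ref{lem:first}.

Given $u\notin X$, let $a\in\B^N$ list the values of the inputs and gates on input $u$, so that $a_N=0$. Take the functions $F_t$ for $a$ and put $\Omega_i=F_i$ for $i\le n$. By (i) and (ii), it only remains to show that $\sum_{t>n}F_t\preceq\frac12$.

For $t>n$ and $j<t$ we define a $0/1$-valued function $\Gamma_{t,j}$, which selects a difference before $t$. If $t$ is a gate, then $\Gamma_{t,j}$ indicates that $j$ is the smallest input of this gate with $\Delta_j=1$. For $t=N+1$ we put $\Gamma_{N+1,N}=\Delta_N$ and $\Gamma_{N+1,j}=0$ for $j<N$. Each $\Gamma_{t,j}$ depends on at most two variables, and
\[
\Gamma_{t,j}=\Delta_j\Gamma_{t,j},\qquad \sum_j\Gamma_{t,j}\preceq1 .
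\]
The equation of gate $t$ gives $\Delta_t\preceq\sum_j\Gamma_{t,j}$, and the axiom $y_N=1$ gives $1\preceq\Delta_N$. With (ii), this shows $F_t\preceq F_t\sum_j\Gamma_{t,j}$ for all $t>n$. Multiplying by $1=\sum_{t'}F_{t'}$ and splitting the sum, we get
\[
\sum_{t>n}F_t\ \preceq\ \sum_{t>n}\sum_{j<t}F_t\Gamma_{t,j}\sum_{t'>j}F_{t'}\ +\ \sum_{t>n}\sum_{j<t}F_t\Gamma_{t,j}\sum_{t'\le j}F_{t'} .
\]
In the first sum, $\Gamma_{t,j}$ contains the factor $\Delta_j$. By (iii), this sum is $\preceq\frac14\sum_{t,j}F_t\Gamma_{t,j}\preceq\frac14$. In the second sum we have $t'\le j<t$. Summing over $j$ first, and then using (ii) and (iii) at the position $t'$, we bound it by
\[
\sum_{t'\le N}F_{t'}\sum_{t>t'}F_t\ =\ \sum_{t'\le N}F_{t'}\Delta_{t'}\sum_{t>t'}F_t\ \preceq\ \frac14\sum_{t'\le N}F_{t'}\ \preceq\ \frac14 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:first}]
Let $B=\max\{2,\lceil\sqrt{\log N}\,\rceil\}$, let $m\ge1$ be minimal with $B^m\ge N$, and let $q$ be a prime between $8mB^2$ and $16mB^2$. Then $m=O(\log N/\log\log N)$ and $\log q=O(\log\log N)$ as $N\to\infty$, so
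\begin{equation}\label{eq:size}
B^m\cdot q^{m+B}=N^{O(1)} .
\end{equation}
Consider the tree whose nodes at depth $l\le m$ are the words $v\in\{0,\dots,B-1\}^l$. The children of $v$ are the words $vi$. We order each level lexicographically and identify the leaves with the positions $1,\dots,B^m$. For positions $t>N$ we set $y_t=a_t=0$.

\medskip\noindent\emph{The new variables.}
Let $\rho,\sigma\in\F_q^m$ be seeds. For a leaf $t$ put $h_t=y_t$, viewed in $\F_q$. For a node $v$ at depth $l<m$ and $0\le i<B$, introduce $\F_q$-valued variables with the defining axioms
\begin{equation}\label{eq:hash}
h_v=\sum_{i'=0}^{B-1}\rho_{l+1}^{\,i'}\,h_{vi'},\qquad\qquad e_{v,i}=\sum_{i'=0}^{i-1}\sigma_{l+1}^{\,i'}\,h_{vi'},
\end{equation}
where $0^0=1$. Each variable is indexed only by the seed coordinates on which it depends. Thus there is one copy of $h_v$ for each $(\rho_{l+1},\dots,\rho_m)$, and one copy of $e_{v,i}$ for each $(\sigma_{l+1},\rho_{l+2},\dots,\rho_m)$. We suppress these indices.

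For each choice of seeds and each node $v$ we add two bags. The \emph{path bag} contains $h_{v'}$ for all nodes $v'$ on the path from the root to $v$, and $e_{v',i}$ for all steps $v'\to v'i$ of this path. If $v$ is not a leaf, the \emph{family bag} contains $h_v$ and all $h_{vi}$ and $e_{v,i}$. These bags have at most $2m+1$ and $2B+1$ variables, respectively. By \eqref{eq:size}, the size is $N^{O(1)}$.

\medskip\noindent\emph{The functions $F_t$.}
Fix $a$. Let $\hat h_v$ and $\hat e_{v,i}$ denote $h_v$ and $e_{v,i}$ minus the values they take when $y=a$. By linearity, they also satisfy \eqref{eq:hash}. Define
\[
w_{\mathrm{root}}=1,\qquad w_{vi}=w_v\cdot\ind{\hat h_{vi}\ne0}\cdot\ind{\hat e_{v,i}=0}.
\]
Each $w_v$ is a $0/1$-valued function of the path bag of $v$. Let $\E$ denote the average over uniformly random seeds, let $\kappa=(1+B^2/q)^m$, and put
\[
F_t=\kappa^{-1}\,\E\,w_t\quad(t\le N),\qquad\qquad F_{N+1}=1-\sum_{t\le N}F_t .
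\]
For a leaf $t$, the function $w_t$ contains the factor $\ind{\hat h_t\ne0}=\Delta_t$. This proves (ii), and shows that $w_t=0$ at the padding positions.

\medskip\noindent\emph{Proof of (i).}
Only $F_{N+1}\succeq0$ needs an argument. Let $v$ have depth $l<m$. By the axioms in its family bag,
\[
\sum_iw_{vi}\ \equiv\ w_v\sum_i\ind{\hat h_{vi}\ne0}\cdot\mathbf 1\Bigl\{\sum_{i'<i}\sigma_{l+1}^{\,i'}\hat h_{vi'}=0\Bigr\}.
\]
Neither $w_v$ nor the variables $h_{vi}$ depend on $\sigma_{l+1}$. Fix any values of the $\hat h_{vi}$ and average the sum on the right over $\sigma_{l+1}$. The first index $i$ with $\hat h_{vi}\ne0$, if there is one, contributes $1$. For each later index, the inner sum is a nonzero polynomial in $\sigma_{l+1}$ of degree less than $B$, so the index contributes at most $B/q$. Hence
\[
\E\sum_iw_{vi}\preceq(1+B^2/q)\,\E\,w_v .
\]
Summing over the nodes of each level and chaining the $m$ levels gives $\E\sum_tw_t\preceq\kappa$, as required.

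\medskip\noindent\emph{Proof of (iii).}
Fix $j\le N$, and let $j_0,\dots,j_m=j$ be the path from the root to $j$. Put
\[
G_l=\prod_{l'=l}^m\ind{\hat h_{j_{l'}}\ne0}.
\]
This is a function of the path bag of $j$, and $G_m=\Delta_j$. For $l<m$, the axiom defining $h_{j_l}$ gives
\[
G_l\equiv G_{l+1}\cdot\mathbf 1\Bigl\{\sum_i\rho_{l+1}^{\,i}\hat h_{j_li}\ne0\Bigr\}.
\]
Neither $G_{l+1}$ nor the variables $h_{j_li}$ depend on $\rho_{l+1}$. When $G_{l+1}=1$, the sum is a nonzero polynomial in $\rho_{l+1}$ of degree less than $B$. So $\E\,G_l\succeq(1-B/q)\,\E\,G_{l+1}$, and chaining gives
\begin{equation}\label{eq:survive}
\E\,G_0\succeq(1-mB/q)\,\Delta_j .
\end{equation}

Now fix all seeds. We claim that every node $v\le j_l$ at depth $l<m$ satisfies
\begin{equation}\label{eq:descend}
G_0\,w_v\ \preceq\ G_0\sum_{i:\ vi\le j_{l+1}}w_{vi}.
\end{equation}
Both sides depend only on the path bags of $v$ and $j$ and the family bag of $v$. Take a consistent assignment to these bags with $G_0w_v=1$. Then $\hat h_v\ne0$: for the root this follows from $G_0=1$, and for other nodes from $w_v=1$. By \eqref{eq:hash} there is a first index $i$ with $\hat h_{vi}\ne0$, and this index has $\hat e_{v,i}=0$. So $w_{vi}=1$. If $v<j_l$, then $vi\le j_{l+1}$ automatically. If $v=j_l$, then $vi\le j_{l+1}$ because $\hat h_{j_{l+1}}\ne0$. This proves \eqref{eq:descend}.

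Summing \eqref{eq:descend} over $v$ and chaining the levels yields
\[
G_0\preceq G_0\sum_{t\le j}w_t\preceq\Delta_j\sum_{t\le j}w_t .
\]
We average over the seeds and use \eqref{eq:survive} together with $\kappa^{-1}\ge1-mB^2/q$. This gives
\[
\Delta_j\sum_{t\le j}F_t\ \succeq\ \Bigl(1-\frac{2mB^2}{q}\Bigr)\Delta_j\ \succeq\ \frac34\,\Delta_j .
\]
Since all the $F_t$ sum to one, (iii) follows.
\end{proof}

\section{Sets of bounded notch}\label{sec:notch}

In this section we remove the loss of a factor of two in Theorem~\ref{thm:circuit} and prove the upper bounds in Theorems~\ref{thm:notch} and~\ref{thm:rank}.

\subsection{Finding differences without error}

Let $r=\lceil\log(n+1)\rceil$ and choose distinct nonzero $\alpha_1,\dots,\alpha_n\in\F_{2^r}$. Let $H$ be the matrix over $\F_2$ whose $i$-th column is $(\alpha_i,\alpha_i^2,\dots,\alpha_i^{2\nu})$, written in a basis over $\F_2$. This is a parity-check matrix of a BCH code. By the Vandermonde determinant,
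\begin{equation}\label{eq:code}
Hz\ne0\quad\text{for every $z\in\F_2^n$ with between $1$ and $2\nu$ ones.}
\end{equation}

We extend the lifting of Theorem~\ref{thm:circuit}. Fix a binary tree of depth $\lceil\log n\rceil$ with leaves $1,\dots,n$. For each row $g$ of $H$ and each node $v$, add a Boolean variable $\pi_{g,v}$. Its intended value is the sum of $g_ix_i$ modulo $2$ over the leaves $i$ below $v$. The axioms say that $\pi_{g,i}=g_ix_i$ at a leaf, and that the variable of an inner node is the sum modulo $2$ of the variables of its children. The following bags are called \emph{small}:
\begin{itemize}
\item the singletons of the variables $x_i$ and $\pi_{g,v}$;
\item for each row $g$ and leaf $i$, the variable $x_i$ together with all $\pi_{g,v}$ such that $v$ is on the path to $i$ or is a sibling of a node on this path;
\item for each of the $2\nu$ blocks of $r$ rows, the root variables of these rows.
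\end{itemize}
There are $n^{O(1)}$ small bags, each with $n^{O(1)}$ assignments. For $s\in\F_2^{2\nu r}$, let $S_s$ indicate that the root variables spell $s$. This function depends on $2\nu$ small bags, and $\sum_sS_s=1$.

Fix $a\in\B^n$. For $I\subseteq[n]$, let $a^I$ be $a$ with the coordinates in $I$ flipped, and write
\[
d_i=|x_i-a_i|,\qquad D_I=\prod_{i\in I}d_i .
\]
The next lemma says that if $I$ is a set of known differences that does not account for the syndrome $s$, then we can find another difference.

\begin{lemma}\label{lem:branch}
Let $|I|\le3\nu$ and $Ha^I\ne s$. There are $0/1$-valued functions $V_i$ for $i\notin I$, each depending on one small bag, such that for every affine function $P$ of $x$,
\[
S_sD_I\,P\ \equiv\ \sum_{i\notin I}V_i\cdot S_sD_{I\cup\{i\}}\,P .
\]
The proof has level $O(\nu)$ and uses only small bags.
\end{lemma}

\begin{proof}
Choose a row $g$ in which $Ha^I$ and $s$ differ. Call a node $v$ \emph{odd} if $\pi_{g,v}$ differs from the corresponding parity of $a^I$. Walk down from the root, moving to the left child if it is odd and to the right child otherwise. For $i\in[n]$, let $V_i$ indicate that the walk ends at leaf $i$. Then $\sum_{i=1}^nV_i=1$, and $V_i$ depends only on the bag of $(g,i)$.

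Consider a consistent assignment with $V_iS_s=1$. The root is odd, so by the axioms every node of the walk is odd. Hence $x_i\ne a^I_i$. This means $d_i=1$ if $i\notin I$, and $d_i=0$ if $i\in I$. Therefore the functions
\[
V_iS_s\,(D_I-D_{I\cup\{i\}})\quad(i\notin I)\qquad\text{and}\qquad V_iS_sD_I\quad(i\in I)
\]
each depend on $O(\nu)$ small bags and vanish on all consistent assignments to them. This remains true after multiplication by a constant or a single variable. Multiplying by $P$ and summing over $i$ proves the lemma.
\end{proof}

\subsection{Obtaining the formulation}

Let \eqref{eq:standard} be valid for $X$ and have notch at most $\nu$. We may assume $\delta>0$. Write $\Lambda=\sum_ic_id_i$ and $c(I)=\sum_{i\in I}c_i$. We will prove $\Lambda\succeq\delta$. In this subsection, $\succeq$ refers to proofs in which every term uses $O(\nu)$ small bags and $O(1)$ other bags. We use repeatedly that
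\begin{equation}\label{eq:pay}
D_I\bigl(\Lambda-c(I)\bigr)=D_I\sum_{i\notin I}c_id_i\succeq0\qquad(|I|\le3\nu).
\end{equation}
The case that Lemma~\ref{lem:branch} does not cover is handled by the circuit.

\begin{lemma}\label{lem:far}
If $|I|\le\nu$, $Ha^I=s$ and $a^I\notin X$, then $S_sD_I(\Lambda-\delta)\succeq0$.
\end{lemma}

\begin{proof}
We first show that every $K\supseteq I$ with $1\le|K\setminus I|\le2\nu$ satisfies
\begin{equation}\label{eq:double}
S_sD_K(\Lambda-2\delta)\succeq0 ,
\end{equation}
using only small bags. We argue by downward induction on $|K|$. If $|K\setminus I|=2\nu$, then $K$ contains two disjoint sets of size $\nu$. Hence $c(K)\ge2\delta$, and \eqref{eq:pay} applies. Otherwise, \eqref{eq:code} gives $Ha^K\ne Ha^I=s$. Lemma~\ref{lem:branch} then reduces \eqref{eq:double} for $K$ to \eqref{eq:double} for the sets $K\cup\{i\}$; if $K=[n]$, the sum in that lemma is empty. Each of the at most $2\nu$ steps multiplies by a function of one small bag, so the level stays $O(\nu)$.

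Now take the functions $\Omega_i$ of Theorem~\ref{thm:circuit} for $u=a^I$. Since $\Omega_i$ contains the factor $\ind{x_i\ne a^I_i}$, we have $\Omega_iD_I=0$ for $i\in I$ and $\Omega_iD_I=\Omega_iD_{I\cup\{i\}}$ for $i\notin I$. Therefore
\[
S_sD_I\Lambda\ \succeq\ S_sD_I\Lambda\sum_{i=1}^n\Omega_i\ =\ \sum_{i\notin I}\Omega_i\,S_sD_{I\cup\{i\}}\Lambda\ \succeq\ 2\delta\,S_sD_I\sum_{i=1}^n\Omega_i\ \succeq\ \delta\,S_sD_I .
\]
The three inequalities use $\sum_i\Omega_i\preceq1$, then \eqref{eq:double}, and then $\sum_i\Omega_i\succeq\frac12$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:notch} and~\ref{thm:rank}]
Fix $s$. We show by downward induction on $|I|\le\nu$ that $S_sD_I(\Lambda-\delta)\succeq0$. There are three cases.
\begin{itemize}
\item If $c(I)\ge\delta$, we use \eqref{eq:pay}. By the notch assumption this covers all $I$ with $|I|=\nu$.
\item If $c(I)<\delta$ and $Ha^I=s$, then $a^I$ violates \eqref{eq:standard}. So $a^I\notin X$, and Lemma~\ref{lem:far} applies.
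\item If $c(I)<\delta$ and $Ha^I\ne s$, we use Lemma~\ref{lem:branch} and the induction hypothesis.
\end{itemize}
Each of the at most $\nu$ steps adds one small bag to the terms. Taking $I=\emptyset$ and summing over $s$ gives $\Lambda\succeq\delta$.

Every term of this proof uses at most $k_0\nu$ small bags and at most $k_0$ other bags, for an absolute constant $k_0$. Declare every union of at most $k_0\nu$ small bags to be a bag. The lifting then has size $C^{O(1)}n^{O(\nu)}$, and the proof has level $k_0+1$. The lifting does not depend on $a$, $c$ or $\delta$. Lemma~\ref{lem:lin} therefore gives the linear program of Theorem~\ref{thm:notch}. If $X$ has notch at most $\nu$, then $Q$ satisfies all inequalities valid for $X$, so $Q=\conv(X)$.

For Theorem~\ref{thm:rank}, take $X=f^{-1}(1)$ and $\nu=1$. For each $a\in f^{-1}(0)$, the inequality $\sum_i|x_i-a_i|\ge1$ is valid for $X$ and has notch one. Hence $\sum_i|x_i-a_i|-\e\succeq0$ for all $\e\le1$. The last statement of Lemma~\ref{lem:lin} gives $\rk_+(M_f-\e\J)\le C(f)^{O(1)}$.
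\end{proof}

\section{Lower bounds}

We now turn a factorization into a circuit. The argument follows the discretization method of Rothvo\ss\ \cite{Rot13} and its semidefinite version by Bri\"et, Dadush and Pokutta \cite{BDP15}.

\begin{proof}[Proof of the second inequalities in Theorems~\ref{thm:rank} and~\ref{thm:notch}]
Suppose that $\dist(a,b)-\e=\langle A_a,B_b\rangle$ with positive semidefinite $r\times r$ matrices.

We first rescale the factors. After restricting to the sum of the ranges of the $B_b$, we may assume that their convex hull contains a positive definite matrix. Let $\bar B$ maximize the determinant over this hull. Replace $B_b$ by $\bar B^{-1/2}B_b\bar B^{-1/2}$ and $A_a$ by $\bar B^{1/2}A_a\bar B^{1/2}$, so that $\bar B$ becomes the identity. First-order optimality of $\log\det$ gives $\Tr B_b\le r$ for all $b$. Also, $\Tr A_a=\langle A_a,\bar B\rangle$ is an average of entries of the matrix, so $\Tr A_a\le n$.

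For $a\in f^{-1}(0)$, consider the affine function
\[
L_a(z,Y)=\sum_i|z_i-a_i|-\e-\langle A_a,Y\rangle
\]
of a vector $z$ and a symmetric matrix $Y$. These functions span a space of dimension $k\le1+n+r^2$. Among them, choose a basis $L_1,\dots,L_k$ of maximum volume. By Cramer's rule, every $L_a$ is a linear combination of this basis with coefficients in $[-1,1]$. Define
\[
\varphi(z)=\min\Bigl\{\max_{i\le k}|L_i(z,Y)|\ :\ Y\text{ positive semidefinite},\ \Tr Y\le r\Bigr\}.
\]
If $f(z)=1$, then $Y=B_z$ shows that $\varphi(z)=0$. If $f(z)=0$, then $L_z(z,Y)\le-\e$ for every feasible $Y$, and hence $\varphi(z)\ge\e/k$.

The coefficients of the $L_i$ have absolute value at most $n+1$, and $z$ and $Y$ are bounded. So we can round the coefficients to $O(\log(n(r+1)/\e))$ bits while changing $\varphi$ by at most $\e/(8k)$. The rounded problem minimizes an explicit convex function over a convex body with polynomially bounded inner and outer radii. The ellipsoid method \cite{GLS88} solves it to additive error $\e/(8k)$ in time polynomial in $n$, $r$ and $\log(1/\e)$. This decides $f(z)$. Hard-wiring the rounded coefficients gives a circuit of the size claimed in Theorem~\ref{thm:rank}.

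For Theorem~\ref{thm:notch}, we may assume $X\ne\B^n$. Let $f$ be the indicator function of $X$. By Fact~\ref{fact:slack}, $\rkp(M_f-\J)\le\xcp(\conv X)+O(1)$, and the case $\e=1$ above applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:language}]
Every edge of the cube has an endpoint of odd parity, so $X_f$ has notch at most one. Clearly $C(X_f)\le C(f)+O(n)$. Conversely, $f(z)=1$ if and only if $(z,z_1\oplus\dots\oplus z_n)\in X_f$, so $C(f)\le C(X_f)+O(n)$. Now apply Theorem~\ref{thm:notch}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
One-way functions yield pseudorandom functions \cite{HILL99,GGM86}. That is, there is a constant $c$ and a family with keys of length $\lambda$ and circuits of size $\lambda^c$ that no polynomial-time oracle algorithm distinguishes from a random function. Restrict the inputs to $n=\lceil A\log\lambda\rceil$ bits, where $A$ is a constant. The polytope $P_f$ has $N$ vertices with $2^n\le N\le2^{n+1}$, and we can list them with $\lambda^{O(A)}$ time and queries.

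If $f$ is pseudorandom, then Corollary~\ref{cor:language} gives $\xc(P_f)\le\lambda^{O(c)}$. This is at most $N^\beta$ when $A$ is large enough in terms of $c$ and $\beta$. If $f$ is uniformly random, then $C(f)\ge2^{n/2}$ with probability $1-o(1)$, by counting circuits. In that case Corollary~\ref{cor:language} gives $\xcp(P_f)\ge N^\gamma$ for an absolute constant $\gamma>0$. An algorithm as in the statement would distinguish the two cases.
\end{proof}

\begin{thebibliography}{FMP$^+$15}
\small
\bibitem[ABTW19]{ABTW19} D. Avis, D. Bremner, H. R. Tiwary, and O. Watanabe, \emph{Polynomial size linear programs for problems in P}, Discrete Appl. Math. 265 (2019).
\bibitem[BDP15]{BDP15} J. Bri\"et, D. Dadush, and S. Pokutta, \emph{On the existence of 0/1 polytopes with high semidefinite extension complexity}, Math. Program. 153 (2015).
\bibitem[BFHS17]{BFHS17} A. Bazzi, S. Fiorini, S. Huang, and O. Svensson, \emph{Small extended formulation for knapsack cover inequalities from monotone circuits}, SODA 2017, arXiv:1609.03737.
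\bibitem[BFHW18]{BFHW18} Y. Benchetrit, S. Fiorini, T. Huynh, and S. Weltge, \emph{Characterizing polytopes in the 0/1-cube with bounded Chv\'atal--Gomory rank}, Math. Oper. Res. 43 (2018).
\bibitem[FHW21]{FHW21} S. Fiorini, T. Huynh, and S. Weltge, \emph{Strengthening convex relaxations of 0/1-sets using Boolean formulas}, Math. Program. 190 (2021), arXiv:1711.01358.
\bibitem[FMP$^+$15]{FMPTW15} S. Fiorini, S. Massar, S. Pokutta, H. R. Tiwary, and R. de Wolf, \emph{Exponential lower bounds for polytopes in combinatorial optimization}, J. ACM 62 (2015).
\bibitem[GGM86]{GGM86} O. Goldreich, S. Goldwasser, and S. Micali, \emph{How to construct random functions}, J. ACM 33 (1986).
\bibitem[GJW18]{GJW18} M. G\"o\"os, R. Jain, and T. Watson, \emph{Extension complexity of independent set polytopes}, SIAM J. Comput. 47 (2018).
\bibitem[GLS88]{GLS88} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver, \emph{Geometric algorithms and combinatorial optimization}, Springer, 1988.
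\bibitem[GPT13]{GPT13} J. Gouveia, P. A. Parrilo, and R. R. Thomas, \emph{Lifts of convex sets and cone factorizations}, Math. Oper. Res. 38 (2013).
\bibitem[HILL99]{HILL99} J. H\aa stad, R. Impagliazzo, L. A. Levin, and M. Luby, \emph{A pseudorandom generator from any one-way function}, SIAM J. Comput. 28 (1999).
\bibitem[Hru12]{Hru12} P. Hrube\v{s}, \emph{On the nonnegative rank of distance matrices}, Inform. Process. Lett. 112 (2012).
\bibitem[Hru20]{Hru20} P. Hrube\v{s}, \emph{On $\epsilon$-sensitive monotone computations}, Comput. Complexity 29 (2020).
\bibitem[KRR22]{KRR22} Y. T. Kalai, R. Raz, and R. D. Rothblum, \emph{How to delegate computations: the power of no-signaling proofs}, J. ACM 69 (2022).
\bibitem[KW90]{KW90} M. Karchmer and A. Wigderson, \emph{Monotone circuits for connectivity require super-logarithmic depth}, SIAM J. Discrete Math. 3 (1990).
\bibitem[LFKN92]{LFKN92} C. Lund, L. Fortnow, H. Karloff, and N. Nisan, \emph{Algebraic methods for interactive proof systems}, J. ACM 39 (1992).
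\bibitem[Mas20]{Mas20} M. Mastrolilli, \emph{High degree sum of squares proofs, Bienstock--Zuckerberg hierarchy, and Chv\'atal--Gomory cuts}, SIAM J. Optim. 30 (2020).
\bibitem[Par26]{Par26} F. Part, \emph{Nonnegative rank bounds for the algebraic monotone calculus}, arXiv:2611.01055 (2026).
\bibitem[Rot13]{Rot13} T. Rothvo\ss, \emph{Some 0/1 polytopes need exponential size extended formulations}, Math. Program. 142 (2013).
\bibitem[Rot17]{Rot17} T. Rothvo\ss, \emph{The matching polytope has exponential extension complexity}, J. ACM 64 (2017).
\bibitem[RR97]{RR97} A. A. Razborov and S. Rudich, \emph{Natural proofs}, J. Comput. System Sci. 55 (1997).
\bibitem[RW89]{RW89} R. Raz and A. Wigderson, \emph{Probabilistic communication complexity of Boolean relations}, FOCS 1989.
\bibitem[SA90]{SA90} H. D. Sherali and W. P. Adams, \emph{A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems}, SIAM J. Discrete Math. 3 (1990).
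\bibitem[ST21]{ST21} D. Steurer and S. Tiegel, \emph{SoS degree reduction with applications to clustering and robust moment estimation}, SODA 2021.
\bibitem[Yan91]{Yan91} M. Yannakakis, \emph{Expressing combinatorial optimization problems by linear programs}, J. Comput. System Sci. 43 (1991).
\end{thebibliography}

\appendix

\section{Proof of the linearization lemma}\label{app:lin}

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
For every union $U$ of at most $k$ bags and every consistent assignment $\alpha$ to $U$, introduce a real unknown $p_{U,\alpha}\ge0$. Require that each $p_U$ sums to one, and that any two distributions $p_U$ and $p_{U'}$ have the same marginal on $U\cap U'$. Let $Q$ be the image of this polytope under the map whose $i$-th coordinate is the probability that $x_i=1$. The program has coefficients in $\{0,\pm1\}$ and can be written in time $M^{O(k)}$. Clearly $Q\subseteq[0,1]^n$. For $b\in X$, the point masses on the intended values at $b$ form a feasible solution, so $X\subseteq Q$.

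Let $p$ be any feasible solution. Choose a default value for each variable. Call a product of indicators $\ind{z=\zeta}$, over distinct variables $z$ and non-default values $\zeta$, a \emph{monomial}. The monomials form a basis of all functions, and those whose variables lie in $U$ span the functions of $U$. A monomial has the same expectation under every $p_U$ that contains its variables. Hence there is a linear functional $\tilde\E$ that agrees with expectation under $p_U$ on the functions of $U$, for every $U$. It is nonnegative on $k$-terms. If $\ell\in\mathcal L$ and $\tilde x\in Q$ is the image of $p$, then $\ell(\tilde x)=\tilde\E\,\ell\ge0$.

Finally, write $\ell\in\mathcal L$ as $\sum_U\ell_U$, where $\ell_U$ is a function of $U$ that is nonnegative on its consistent assignments. Evaluating at the intended values for $b\in X$ gives
\[
\ell(b)=\sum_U\ \sum_{\alpha\text{ consistent}}\ell_U(\alpha)\cdot\ind{\text{the intended values at $b$ restrict to $\alpha$ on $U$}}.
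\]
This is a nonnegative factorization with $M^{O(k)}$ summands.
\end{proof}

\end{document}
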